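\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\bS}{\mathbb S}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bw}{\mathbf w}
\newcommand{\sA}{\mathsf A}
\newcommand{\sC}{\mathsf C}
\newcommand{\app}{\mathrm{app}}
\newcommand{\vo}{v_{\text{\o}}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
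\numberwithin{equation}{section}

\begin{document}
\title[Force-free and magnetohydrodynamic limits]{Force-Free and Magnetohydrodynamic Limits of the Relativistic Vlasov-Maxwell-Boltzmann System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Force-free electrodynamics and ideal relativistic magnetohydrodynamics are the standard macroscopic models of a relativistic plasma, but their derivations from kinetic theory have been formal. In a periodic box, we prove that every smooth magnetically dominated force-free field is a limit of nonnegative classical solutions of the multi-species relativistic Vlasov-Maxwell-Boltzmann system, on any compact time interval on which it exists. We also derive ideal relativistic magnetohydrodynamics, for smooth flows of any size and for data which need not be in local equilibrium or satisfy Ohm's law. In these limits the Lorentz force is as strong as the collisions. We control it with momentum regularity estimates obtained from the two-frame splitting of Guo and Strain.
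\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction and formulation}

In 2011 the relativistic Euler equations were derived from the relativistic Boltzmann equation \cite{SS}. Ten years later the electromagnetic field was included, and the Euler-Maxwell system was obtained for electrons on a fixed ion background \cite{GX}. The models most used for relativistic plasmas are of a different kind. One is ideal relativistic magnetohydrodynamics \cite{An}. The other, which applies when the field carries much more energy than the particles, is the force-free electrodynamics of pulsar and black hole magnetospheres \cite{GJ,BZ}. In both of them the current is not a moment of the limiting distribution, and Amp\`ere's law serves only to define it. To our knowledge neither model has been derived rigorously from a kinetic equation. In this paper we derive both.

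We consider finitely many species $a$, with masses $m_a>0$ and charges $e_a\in\R$, among which both signs occur. The densities $F_a(t,x,p)\ge0$, where $x\in\T^3$ and $p\in\R^3$, and the fields $E,B$ satisfy
\begin{gather}
\ep(\pa_t+\hat p\cdot\nabla_x)F_a+e_a(E+\hat p\times B)\cdot\nabla_pF_a=Q_a(F,F),\label{boltz}\\
\ep(\pa_tE-\nabla\times B)=-J,\qquad \pa_tB+\nabla\times E=0,\label{maxw}\\
\ep\nabla\cdot E=\rho,\qquad\nabla\cdot B=0.\label{gauss}
\end{gather}
Here $p^0=\sqrt{m_a^2+|p|^2}$, $\hat p=p/p^0$ and $(\rho,J)=\sum_ae_a\int(1,\hat p)F_a\,dp$. The speed of light is one. This is the system with $\ep=1$ observed on lengths and times of order $1/\ep$. No physical constant is rescaled.

\subsection{The collision operator}
Let $p,p'$ belong to species $a$ and $q,q'$ to species $b$. Then
\begin{gather}
Q_a(F,G)=\sum_b\int\{F_a(p')G_b(q')-F_a(p)G_b(q)\}\,d\mu_{ab},\notag\\
d\mu_{ab}=\frac{s\,\sigma_{ab}}{p^0}\,\delta^{(4)}(p+q-p'-q')\frac{dq}{q^0}\frac{dp'}{p'^0}\frac{dq'}{q'^0}=\vo\,\sigma_{ab}\,d\Omega\,dq.\label{dmu}
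\end{gather}
The element $d\Omega$ measures the direction of $p'$ in the center of momentum frame, and
\[
\zeta=\frac{p^0q^0-p\cdot q}{m_am_b}\ge1,\quad s=m_a^2+m_b^2+2m_am_b\zeta,\quad \vo=\frac{m_am_b\sqrt{\zeta^2-1}}{p^0q^0}\le2 .
\]
Let $\theta$ be the angle between $p$ and $p'$ in that frame.

\medskip\noindent\textbf{Hypothesis on the collision kernel.} The cross sections $\sigma_{ab}=\sigma_{ba}$ are measurable functions of $(\zeta,\theta)$, bounded above and below by positive constants. For $\zeta\ge2$ they are smooth in $\zeta$, and each $\pa_\zeta^j\sigma_{ab}$ is bounded. Hard balls, for which $\sigma_{ab}$ is constant, are included.
\medskip

The measure $p^0d\mu_{ab}$ is Lorentz invariant. The measure $d\mu_{ab}\,dp$ is invariant under $(p,q)\leftrightarrow(p',q')$ and under the exchange of the two particles. Thus collisions conserve the number of each species, the momentum and the energy.

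\subsection{The two limit systems}
A local Maxwellian is a function
\[
M_a=\exp(\alpha_a+\lambda\cdot p-\lambda^0p^0),\qquad\lambda^0>|\lambda|.
\]
Its velocity is $v=\lambda/\lambda^0$, its temperature is $T=((\lambda^0)^2-|\lambda|^2)^{-1/2}$, and $u^\mu=T\lambda^\mu$. With the Minkowski metric $\eta$ of signature $(-,+,+,+)$, one has \cite{CK}
\[
\int p^\mu M_a\frac{dp}{p^0}=n_au^\mu,\qquad \Theta^{\mu\nu}:=\sum_a\int p^\mu p^\nu M_a\frac{dp}{p^0}=hu^\mu u^\nu+P\eta^{\mu\nu},
\]
where $n_a=e^{\alpha_a}Z_a(T)$, $P=T\sum n_a$, $h=\sum n_ah_a(T)$, and in terms of Bessel functions
\[
Z_a(T)=4\pi m_a^2TK_2(m_a/T),\qquad h_a(T)=m_aK_3(m_a/T)/K_2(m_a/T).
\]
We call $M$ \emph{neutral} if $\sum e_an_a=0$. For macroscopic fields $(\bar E,\bar B)$ we define $\bar\rho=\nabla\cdot\bar E$ and $\bar J=\nabla\times\bar B-\pa_t\bar E$. Ideal relativistic magnetohydrodynamics is the system
\begin{equation}\label{MHD}
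\begin{gathered}
\pa_\mu(n_au^\mu)=0,\qquad\textstyle\sum_ae_an_a=0,\\
\pa_\mu\Theta^{\mu0}=\bar J\cdot\bar E,\qquad\pa_\mu\Theta^{\mu i}=(\bar\rho\bar E+\bar J\times\bar B)^i,\\
\pa_t\bar B+\nabla\times\bar E=0,\qquad\nabla\cdot\bar B=0,\qquad\bar E=-v\times\bar B .
\end{gathered}
\end{equation}
Force-free electrodynamics involves the fields alone:
\begin{equation}\label{FF}
\begin{gathered}
\bar\rho\bar E+\bar J\times\bar B=0,\qquad\pa_t\bar B+\nabla\times\bar E=0,\qquad\nabla\cdot\bar B=0,\\
\bar E\cdot\bar B=0,\qquad|\bar E|<|\bar B|.
\end{gathered}
\end{equation}
Both systems are symmetrizable hyperbolic \cite{RS,CR}, so smooth data give smooth solutions for a short time. We say that a smooth neutral Maxwellian $M$ is \emph{carried} by a solution of \eqref{FF} if $\bar E=-v\times\bar B$ and
\begin{equation}\label{carried}
\pa_\mu(n_au^\mu)=0,\qquad\xi_\nu\pa_\mu\Theta^{\mu\nu}=0\quad\text{for }\xi\in\operatorname{span}\{(1,v),(0,\bar B)\}.
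\end{equation}

\section{Statement of the main results}

Fix any $t_*>0$ and put $Y=[0,t_*]\times\T^3$. The space $H^N$, always with $N\ge4$, is taken over $\T^3\times\R^3$ or over $\T^3$ as appropriate. A \emph{solution on $Y$} of \eqref{boltz}--\eqref{gauss} is one for which $(e^{\kappa p^0}F,E,B)\in C([0,t_*];H^N)$ for some $\kappa>0$.

\begin{theorem}\label{thmFF}
Let $(\bar E,\bar B)$ be a smooth solution of \eqref{FF} on $Y$. Then it carries a Maxwellian $M$ on all of $Y$. For any such $M$ and any $N\ge4$ there are $\delta_0,C>0$, and for each $\delta\in(0,\delta_0]$ there is $\ep_0(\delta)>0$, with the following property. If $0<\ep\le\ep_0(\delta)$, then the data
\begin{equation}\label{dataFF}
F_a^\ep=M_a\Big(\delta+\frac{\ep\,e_a\nabla\cdot\bar E}{\sum_be_b^2\,n_bu^0}\Big),\qquad(E^\ep,B^\ep)=(\bar E,\bar B)\qquad\text{at }t=0
\end{equation}
give a unique solution of \eqref{boltz}--\eqref{gauss} on $Y$. It satisfies $F^\ep\ge0$ and
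\[
\sup_{0\le t\le t_*}\Big\{\|(E^\ep-\bar E,B^\ep-\bar B)\|_{H^N}+\|\delta^{-1}F^\ep-M\|_{H^N}\Big\}\le C\delta .
\]
\end{theorem}

The parameter $\delta$ measures the ratio of particle energy to field energy. The proof passes through \eqref{MHD}, for which we obtain more. Let $\cS$ be the Schwartz class in $p$, with one component for each species, and let $\bS=\cS\times\R^6$. Given a solution of \eqref{MHD}, we consider data
\begin{equation}\label{data}
F^\ep=M+\sqrt M(f^0+\ep f^1),\quad E^\ep=\bar E+E^0+\ep E^1,\quad B^\ep=\bar B+\ep B^1\quad\text{at }t=0 .
\end{equation}
Here $V^0=(f^0,E^0,0)\in C^\infty(\T^3;\bS)$ is fixed. The triple $V^1=(f^1,E^1,B^1)$ may depend on $\ep$, but stays bounded in $C^\infty(\T^3;\bS)$. We require that at each $x$ the leading part of the data have the same particle numbers, momentum and energy as $(M,\bar E,\bar B)$:
\begin{equation}\label{match}
\begin{gathered}
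\int\sqrt{M_a}f^0_a\,dp=0,\qquad\sum_a\int p\sqrt{M_a}f_a^0\,dp+E^0\times\bar B=0,\\
\sum_a\int p^0\sqrt{M_a}f^0_a\,dp+\bar E\cdot E^0+\tfrac12|E^0|^2=0 .
\end{gathered}
\end{equation}

\begin{theorem}\label{thmMHD}
Let $(M,\bar E,\bar B)$ be a smooth solution of \eqref{MHD} on $Y$. There are $r_0,\kappa>0$ with the following property. Suppose that the data \eqref{data} satisfy $F^\ep\ge0$, \eqref{gauss}, \eqref{match} and
\[
\sup_x\big(\|f^0\|_{L^2_p}+|E^0|\big)\le r_0 .
\]
Then for each $N\ge4$ and all sufficiently small $\ep$ there is a unique solution of \eqref{boltz}--\eqref{gauss} on $Y$. It satisfies $F^\ep\ge0$ and, with $C,c>0$ independent of $\ep$ and $t$,
\begin{gather}
\|e^{\kappa p^0}(F^\ep-M)(t)\|_{H^N}+\|(E^\ep-\bar E,B^\ep-\bar B)(t)\|_{H^N}\le C(\ep+e^{-ct/\ep}),\label{conv}\\
\|(\ep^{-1}J^\ep-\bar J)(t)\|_{H^{N-1}}\le C(\ep+\ep^{-1}e^{-ct/\ep}).\label{convJ}
\end{gather}
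If $V^0=0$, the exponential term in \eqref{conv} can be omitted.
\end{theorem}

There is no restriction on the size of $\bar B$, on the velocity $|v|<1$, or on the variation of the temperature. Since $r_0$ does not depend on $\ep$, local equilibrium and Ohm's law are produced by the dynamics. By \eqref{convJ} the rate $\ep$ is optimal unless $\bar J\equiv0$. The results have three limitations: they stop at the first singularity of the limit, they do not cover the Coulomb kernel, and we do not quantify $\ep_0(\delta)$ in Theorem \ref{thmFF}.

The fluid limits of charged gases have a large literature. Arguments based on the Hilbert expansion go back to Caflisch \cite{Ca}, and initial layers were included by Lachowicz \cite{La}. The rigorous relativistic results closest to ours are those of Guo and Xiao \cite{GX}, of Ouyang, Wu and Xiao \cite{OWX} for Landau collisions, and of Wang, Xiong and Zhang \cite{WXZ}, who also let the speed of light tend to infinity. They treat one species, with a Lorentz force which is smaller than the collision term by a factor $\ep$, and they lead to the Euler-Maxwell or Euler-Poisson system. For two Newtonian species, incompressible viscous limits near a global Maxwellian are studied in \cite{AS,JL,Zh}. Formal derivations of compressible magnetohydrodynamics are given in \cite{JM}, and in \cite{DMNR,KD} for the relativistic case. The force-free system is obtained formally from \eqref{MHD} by neglecting the inertia of the plasma; see \cite{Ko,GrJ}.

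The first difficulty is that the force in \eqref{boltz} belongs to the leading operator. Each spatial derivative of the equation therefore creates a momentum derivative with a coefficient of size $1/\ep$. Only the collisions can absorb this term, so they must damp momentum derivatives of every order with no loss of weight. Moreover the relativistic gyration frequency depends on the energy. The resulting shear is proportional to $|\bar B|$ and can exceed the collision frequency. We overcome it by measuring momentum derivatives in a metric averaged along the gyration. The second difficulty is particular to Theorem \ref{thmFF}. The flow \eqref{carried} along the field lines may form a shock while the field is still smooth. We prevent this by letting the plasma stream along the field lines at nearly the speed of light.

\subsection{Two frames for the collision operator}
Glassey and Strauss \cite{GlS} found that the derivatives of the post-collisional momenta grow with $|p|$ in their parametrization. In the center of momentum parametrization the derivatives do not grow, but they are singular. The idea of Guo and Strain \cite{GS} is to split the collision integral and to use each parametrization only where its defect is absent. What remains is a power of $|q|$, which a Maxwellian absorbs.

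This idea is the basis of our estimates. Since we allow unequal masses and angular dependence, we split according to the invariant $\zeta$. For bounded $\zeta$ we use the rest frame of $p$. It freezes the nonsmooth factors of the kernel, as the substitution $u=p^0q-q^0p$ does in \cite{GS}. For large $\zeta$ we use the center of momentum angles. The original splitting is also used in \cite{WXZ}. A different route to momentum regularity, through commuting vector fields, is taken in \cite{CL}.

\subsection{Notation}
We write $\ang p=\sqrt{1+|p|^2}$, $D=\pa_t+\hat p\cdot\nabla_x$, $y=(t,x)$, and $\pa_\beta$ for a derivative in $p$. The inner product of $L^2_p$, summed over the species, is $\ang{\cdot,\cdot}$. For integers $k,\ell\ge0$ the norm of $H^k_\ell$ is
\[
|f|_{k,\ell}^2=\sum_{|\beta|\le k}\|\ang p^\ell\pa_\beta f\|_{L^2_p}^2,\qquad|f|_0=|f|_{0,0}.
\]
For $V=(f,E,B)$ we put $|V|_{k,\ell}=|f|_{k,\ell}+|E|+|B|$. The notation $A\lesssim B$ means $A\le CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. We fix a smooth cutoff $\chi$ with $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$.

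We use the standard theory of quasilinear symmetric hyperbolic systems on $\T^3$ \cite{Ka,Ma}: local existence, the $H^N$ energy estimate, continuation of a smooth solution while it is bounded in $H^N$ and takes values in a compact set of states, and persistence of a smooth solution on a compact time interval under small smooth changes of the coefficients.

\subsection{Organization of the paper}
Section \ref{secmom} contains the momentum regularity estimates. In Section \ref{seclin} we use them to study the linearized operator with its Lorentz force. Theorem \ref{thmMHD} is proved in Section \ref{secMHD} and Theorem \ref{thmFF} in Section \ref{secFF}.

\section{Momentum derivatives of the collision operator}\label{secmom}

In this section the pair $(a,b)$ is fixed and all functions are scalar. We define
\[
\cG(w;f,g)=\int w(q)f(p')g(q')\,d\mu,\qquad\cI(w;g)=\int w(q)g(q)\,d\mu .
\]

\begin{theorem}\label{thmcoll}
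Let $w,w_1$ be Schwartz functions. Then $|\pa_\beta\cI(w;g)(p)|\lesssim|g|_{|\beta|,0}$, and
\begin{equation}\label{bilin}
|\cG(w;f,g)|_{k,\ell}+|f\,\cI(w;g)|_{k,\ell}\lesssim\sum_{i+j\le k}\big(|f|_{i,\ell}|g|_{j,0}+|f|_{i,0}|g|_{j,\ell}\big).
\end{equation}
If $\mathsf Kf$ is one of $\cG(w;f,w_1)$, $\cG(w;w_1,f)$ and $w_1\cI(w;f)$, then $\mathsf K$ is compact on each $H^k_\ell$, and for $R\ge1$
\begin{equation}\label{tail}
|\mathbf 1_{|p|\ge R}\,\pa_\beta\mathsf Kf|_0\lesssim R^{-1}|f|_{|\beta|,0}.
\end{equation}
The constants depend on finitely many seminorms of $w$ and $w_1$.
\end{theorem}

The theorem will follow from a formula for differentiating the collision integral.

\begin{lemma}\label{lemdiff}
For each $\beta$ there are an integer $n$ and measurable functions $c_{\beta\gamma}(p,q,p',q')$ with $|c_{\beta\gamma}|\lesssim\ang q^n$ such that, for all Schwartz functions $\Phi$ on $\R^9$,
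\[
\pa_\beta\int\Phi(q,p',q')\,d\mu=\sum_{|\gamma|\le|\beta|}\int c_{\beta\gamma}\,(\pa^\gamma\Phi)(q,p',q')\,d\mu .
\]
\end{lemma}

We split $d\mu=\chi(\zeta)d\mu+(1-\chi(\zeta))d\mu$ and prove the formula for each part.

\subsection{Estimates in the rest frame}
Let $\Lambda_p$ be the pure boost which takes $(m_a,0)$ to $(p^0,p)$. Its entries are $p^\mu/m_a$ and $\delta_{ij}+p_ip_j/(m_a(p^0+m_a))$, so all their derivatives of positive order are bounded. By Lorentz invariance
\[
\int\chi(\zeta)\Phi\,d\mu=\frac{m_a}{p^0}\int\chi(\bar\zeta)\,\Phi(\Lambda_p\bar q,\Lambda_p\bar p',\Lambda_p\bar q')\,d\bar\mu,
\]
where $d\bar\mu$ is the measure \eqref{dmu} at $p=0$. Neither $d\bar\mu$ nor $\bar\zeta=\bar q^0/m_b$ depends on $p$. On the support of $\chi(\bar\zeta)$ the three barred momenta are bounded. We differentiate under the integral, use $|\pa_\beta(1/p^0)|\lesssim1/p^0$, and undo the boost. This gives the formula with bounded coefficients.

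\subsection{Estimates in the center of momentum frame}
On $\zeta\ge2$ we keep $q$ and the scattering angles fixed. As four-vectors,
\[
p'=p\cos\theta+(1-\cos\theta)A\,(p+q)+k\,e\sin\theta,\qquad q'=p+q-p',
\]
where $A=(m_a^2+m_am_b\zeta)/s$, $k=m_am_b\sqrt{(\zeta^2-1)/s}$, and $e$ is a unit vector orthogonal to $p$ and $q$. One checks this in the center of momentum frame, where $p=A(p+q)+(0,k\mathbf n)$ with $|\mathbf n|=1$.

Let $\Lambda_q$ be the pure boost which takes $(m_b,0)$ to $(q^0,q)$, and let $\tilde p$ be the spatial part of $\Lambda_q^{-1}p$. Then $|\tilde p|=m_a\sqrt{\zeta^2-1}\ge m_a$. Take a partition of unity in $\tilde p/|\tilde p|$ with two patches, on each of which $\tilde p^\perp$ has a smooth orthonormal basis $\mathbf e_1,\mathbf e_2$, homogeneous of degree zero. Then
\[
\Lambda_q^{-1}e=(0,\mathbf e_1\cos\varphi+\mathbf e_2\sin\varphi),\qquad d\Omega=\sin\theta\,d\theta\,d\varphi .
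\]
On $\zeta\ge2$ the functions $A$ and $k$ are symbols in $\tilde p$ of orders $0$ and $1/2$. Hence $\Lambda_q^{-1}p'$ is a symbol of order one in $\tilde p$, uniformly in $(\theta,\varphi)$, and its derivatives of positive order are bounded. Since $|\Lambda_q^{\pm1}|\lesssim\ang q$ and $|\pa_\beta\tilde p|\lesssim\ang q$ for $\beta\ne0$, we obtain
\[
|\pa_\beta p'|+|\pa_\beta q'|\lesssim\ang q^{|\beta|+1},\qquad\beta\neq0 .
\]
Next, $\vo=m_b|\tilde p|/(p^0q^0)$ and $|\tilde p|\lesssim p^0q^0$. So the product of $(1-\chi)\sigma\vo$ with the angular cutoff has derivatives $O(\ang q^{|\beta|})$. Finally $p^0\lesssim\zeta q^0$, which gives
\begin{equation}\label{vlow}
\sigma\vo\gtrsim\ang q^{-2}\qquad\text{for }\zeta\ge2 .
\end{equation}
We differentiate under the integral $\int\!\cdots d\Omega\,dq$ and divide by $\sigma\vo$. This completes the proof of Lemma \ref{lemdiff}.

\begin{proof}[Proof of Theorem \ref{thmcoll}]
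By density we may take $f,g$ in the Schwartz class. The bound on $\cI$ follows from Lemma \ref{lemdiff} and the Cauchy-Schwarz inequality, and it gives the second term of \eqref{bilin}. In the same way
\[
|\pa_\beta\cG(w;f,g)|^2\lesssim\sum_{|\beta_1|+|\beta_2|\le|\beta|}\int|\pa_{\beta_1}f(p')|^2|\pa_{\beta_2}g(q')|^2\,d\mu .
\]
We multiply by $\ang p^{2\ell}\lesssim\ang{p'}^{2\ell}+\ang{q'}^{2\ell}$, integrate in $p$, and exchange $(p,q)$ with $(p',q')$. Since $\sigma\vo$ is bounded, \eqref{bilin} follows.

By Lemma \ref{lemdiff}, $\pa_\beta\mathsf Kf$ is a sum of integral operators applied to $\pa_\gamma f$, $|\gamma|\le|\beta|$. We claim that their kernels satisfy, for every $n$,
\begin{equation}\label{kernel}
|\mathsf k(p,r)|\lesssim\ang p^{-1}|p-r|^{-1}\ang{p-r}^{-n}.
\end{equation}
This is clear for $w_1\cI(w;f)$. In the other two cases let $r\in\{p',q'\}$ be the argument of $f$, and let $o=q+p-r$ be the other outgoing four-momentum, of mass $m_o$. The integrand decays rapidly in $q$ and in $o$. Also $s\lesssim r^0o^0$ and $\ang{p-r}\lesssim\ang q\ang o$. Integrating out $o$ in \eqref{dmu}, we find
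\[
|\mathsf k(p,r)|\lesssim\ang p^{-1}\ang{p-r}^{-n}\int\ang q^{-3}\,\delta(o_\mu o^\mu+m_o^2)\,\frac{dq}{q^0}.
\]
The argument of this delta function is $2q\cdot(p-r)$ plus terms which depend on $q$ only through $|q|$. Its integral over the directions of $q$ is therefore at most $\pi/(|q||p-r|)$. This proves \eqref{kernel}. By Schur's test, the part $|p|\ge R$ of such an operator has norm $O(1/R)$ on $H^0_\ell$. The part $|p|\le R$ is Hilbert-Schmidt. Compactness and \eqref{tail} follow.
\end{proof}

\section{The linear estimates}\label{seclin}

In this section and the next, $(M,\bar E,\bar B)$ is a fixed smooth solution of \eqref{MHD} on $Y$. All constants are uniform in $y\in Y$.

The collision frequency $\nu_a=\sum_b\int M_b(q)\,d\mu_{ab}$ is bounded with all its derivatives. The set $\{q:\zeta\le2\}$ has a finite $dq/q^0$ measure which does not depend on $p$. So \eqref{vlow} gives $\nu_a\ge\nu_0>0$. We fix $\kappa>0$ with
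\begin{equation}\label{kappa}
2\kappa|e_a||\bar E|\le\nu_0,\qquad2\kappa<\inf_Y(\lambda^0-|\lambda|),
\end{equation}
and put $\omega=e^{-\kappa p^0}$. Then $\sqrt M/\omega\in C^\infty(Y;\cS)$. For $w=\sqrt M$ or $w=\omega$ we have $w_a(p)w_b(q)=w_a(p')w_b(q')$, and hence
\[
\Gamma_w(f,g):=w^{-1}Q(wf,wg)=\Big(\sum_b\cG_{ab}(w_b;f_a,g_b)-f_a\,\cI_{ab}(w_b;g_b)\Big)_a .
\]
Moreover $\Gamma_w(f,M/w)+\Gamma_w(M/w,f)=-\nu f+K_wf$, where $K_w$ is a sum of operators of the type $\mathsf K$. Theorem \ref{thmcoll} applies to $\Gamma_w$, to $K_w$, and to their derivatives in $y$. We write $\Gamma=\Gamma_{\sqrt M}$ and $L=\nu-K_{\sqrt M}$.

The operator $L$ is self-adjoint and nonnegative on $L^2_p$, and $Lf=0$ exactly when $f/\sqrt M$ is a collision invariant. It is Fredholm of index zero on every $H^k_0$, so its null vectors are smooth. By the classical description of the invariants \cite{CK}, they are
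\begin{equation}\label{null}
f_a=(\dot\alpha_a+\dot\lambda\cdot p-\dot\lambda^0p^0)\sqrt{M_a}.
\end{equation}
Let $\mathbf P$ be the orthogonal projection onto this space and put $f^\perp=f-\mathbf Pf$. Weyl's theorem and norm continuity in $y$ give
\begin{equation}\label{gap}
\ang{Lf,f}\gtrsim|f^\perp|_0^2 .
\end{equation}

\subsection{The perturbed system}
Following Godunov's symmetrization of magnetohydrodynamics \cite{Go}, we add multiples of \eqref{gauss} to \eqref{maxw}. With
\[
\cT_{\rm em}(E,B)=(-\nabla\times B+v\,\nabla\cdot E,\ \nabla\times E+v\,\nabla\cdot B),
\]
we will solve \eqref{boltz} together with
\begin{equation}\label{maxw2}
\ep(\pa_t+\cT_{\rm em})(E^\ep,B^\ep)=(v\rho-J,\,0).
\end{equation}
Since $\pa_t\rho+\nabla\cdot J=0$, both $d=\nabla\cdot B^\ep$ and $d=\ep\nabla\cdot E^\ep-\rho$ then satisfy $\pa_td+\nabla\cdot(vd)=0$. So \eqref{gauss} propagates, and \eqref{maxw} holds.

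We write $F^\ep=M+\sqrt Mf$, $(E^\ep,B^\ep)=(\bar E+E,\bar B+B)$ and $V=(f,E,B)$. We define
\begin{gather*}
X=e_a\big((\hat p-v)\times\bar B\big)\cdot\nabla_p,\qquad Z_V=e_a(E+\hat p\times B)\cdot\nabla_p,\\
\psi_a=e_a(\hat p-v)\sqrt{M_a},\qquad\fe(V)=E+v\times B .
\end{gather*}
The vector fields $X$ and $Z_V$ are divergence free in $p$. From $\nabla_pM=-\lambda^0(\hat p-v)M$ we get $XM=0$ and $Z_VM=-\lambda^0e_a(\hat p-v)\cdot\fe(V)M$. The system becomes
\begin{equation}\label{pert}
\ep(\pa_t+\cT)V+\cA V=\cN(V,V)+\ep S,
\end{equation}
where
\begin{align*}
\cT V&=\big(\hat p\cdot\nabla_xf+\tfrac12(D\log M)f,\ \cT_{\rm em}(E,B)\big),\\
\cA V&=\big((L+X)f-\lambda^0\psi\cdot\fe(V),\ \ang{\psi,f},\ 0\big),\\
\cN(V,V')&=\big(\Gamma(f,f')-Z_Vf'+\tfrac12\lambda^0e_a(\hat p-v)\cdot\fe(V)f',\ 0,\ 0\big),\\
S&=-\big(M^{-1/2}DM,\ (\pa_t+\cT_{\rm em})(\bar E,\bar B)\big).
\end{align*}
Since $|v|<1$, the following form is an inner product on $\bS$ at each $y$:
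\begin{equation}\label{inner}
[V,V']=\ang{f,f'}+\lambda^0\big\{(E+v\times B)\cdot E'+(B-v\times E)\cdot B'\big\}.
\end{equation}
Let $(\dot\alpha,\dot\lambda^0,\dot\lambda)$ be the coefficients of $\mathbf Pf$ in \eqref{null}, and put
\[
z(V)=\lambda^0\fe(V)-\bar B\times(\dot\lambda-\dot\lambda^0v),\qquad\cK=\{V:f^\perp=0,\ z(V)=0\}.
\]
The finite dimensional space $\cK$ is parametrized by $(\dot\alpha,\dot\lambda^0,\dot\lambda,B)$. Let $\Pi$ be the projection onto $\cK$ which is orthogonal for \eqref{inner}.

\begin{lemma}\label{lemstr}
The principal part of $\cT$ is symmetric for \eqref{inner}. We have $\mathbf P\psi=0$, $[\cA V,V]=\ang{Lf,f}$, and
\begin{equation}\label{Aform}
\cA V=\big((L+X)f^\perp-\psi\cdot z(V),\ \ang{\psi,f^\perp},\ 0\big).
\end{equation}
Moreover $\cA\Pi=\Pi\cA=0$ and $\Pi S=0$.
\end{lemma}

\begin{proof}
If $\nabla$ is replaced by $\xi$ in $\cT_{\rm em}(E,B)$, its product with $(E',B')$ is $\lambda^0$ times
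\begin{multline*}
\xi\cdot(E\times B'+E'\times B)-(v\cdot\xi)(E\cdot E'+B\cdot B')\\
+(v\cdot E)(\xi\cdot E')+(v\cdot E')(\xi\cdot E)+(v\cdot B)(\xi\cdot B')+(v\cdot B')(\xi\cdot B).
\end{multline*}
This is symmetric. For $f$ as in \eqref{null}, integration by parts and neutrality give
\[
\lambda^0\ang{\psi,f}=\sum_ae_a\int(\dot\lambda-\dot\lambda^0\hat p)M_a\,dp=(\dot\lambda-\dot\lambda^0v)\,u^0\sum_ae_an_a=0 .
\]
For the same $f$ we have $Xf=\psi\cdot(\bar B\times(\dot\lambda-\dot\lambda^0v))$. This proves \eqref{Aform} and $\cA\Pi=0$. The terms containing $X$ and $\psi$ are skew for \eqref{inner}, so $[\cA V,V']+[V,\cA V']=2\ang{Lf,f'}$. Taking $V'\in\cK$ gives $\Pi\cA=0$.

Finally let $\dot V=(\dot f,\dot E,\dot B)\in\cK$. Because $\bar E=-v\times\bar B$, we have
\[
\lambda^0\fe(\dot V)\cdot(\bar J-v\bar\rho)=\dot\lambda\cdot(\bar\rho\bar E+\bar J\times\bar B)-\dot\lambda^0\bar J\cdot\bar E .
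\]
It follows that
\begin{equation}\label{weak}
\begin{split}
-[S,\dot V]={}&\sum_a\dot\alpha_a\pa_\mu(n_au^\mu)+\dot\lambda_i\big\{\pa_\mu\Theta^{\mu i}-(\bar\rho\bar E+\bar J\times\bar B)^i\big\}\\
&-\dot\lambda^0\big\{\pa_\mu\Theta^{\mu0}-\bar J\cdot\bar E\big\}\\
&+\lambda^0(\dot B-v\times\dot E)\cdot(\pa_t\bar B+\nabla\times\bar E+v\,\nabla\cdot\bar B).
\end{split}
\end{equation}
This vanishes by \eqref{MHD}.
\end{proof}

The identity \eqref{weak} itself uses only $\bar E=-v\times\bar B$. We will need this remark in Section \ref{secFF}.

\subsection{Coercivity for momentum derivatives}
The following metric is of the adapted kind familiar from smooth dynamics. We write $\mathcal L_X$ for the Lie derivative in $p$.

\begin{lemma}\label{lemmetric}
For each $\eta\in(0,1]$ there are Riemannian metrics $\fh_a(y,p)$ on $\R^3_p$ which are uniformly positive, are bounded with all derivatives in $(y,p)$, and satisfy $-\eta\fh\le\mathcal L_X\fh\le\eta\fh$.
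\end{lemma}

\begin{proof}
The flow of $p^0X$ solves the linear equations
\[
\frac{dp}{d\varsigma}=e_a(p^0\bar E+p\times\bar B),\qquad\frac{dp^0}{d\varsigma}=e_a\bar E\cdot p .
\]
It consists of Lorentz transformations $\Lambda^\varsigma$. They fix $u$, because $\bar E+v\times\bar B=0$, and so they are uniformly bounded. The flow of $X$ is $\phi_\tau(p)=\Lambda^\varsigma p$, where $\tau=\int_0^\varsigma(\Lambda^{\varsigma'}p)^0d\varsigma'$. Thus $|\varsigma|\lesssim|\tau|$. Differentiation at fixed $\tau$ gives $(\Lambda^\varsigma p)^0|\nabla_p\varsigma|\lesssim|\varsigma|$. As $X$ is bounded, we conclude that $|\nabla_p\phi_\tau|\lesssim1+|\tau|$. Define
\[
\fh=\int_{-\tau_*}^{\tau_*}e^{-\eta|\tau|/2}\,\phi_\tau^*(|dp|^2)\,d\tau .
\]
For $\tau_*\ge1$ this has a positive lower bound independent of $\tau_*$. Integration by parts in $\tau$ bounds $\pm\mathcal L_X\fh$ by $\frac\eta2\fh+C\tau_*^2e^{-\eta\tau_*/2}|dp|^2$. We fix $\tau_*$ large. The derivatives of $\fh$ are bounded because those of $X$ are.
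\end{proof}

The weight $\varpi=\lambda^0p^0-\lambda\cdot p\approx\ang p$ satisfies $X\varpi=0$. For each $j\ge0$ we choose $\fh$ with $j\eta\le\nu_0/2$ and set
\[
\ang{f,g}_{j,\ell}=\sum_a\int\varpi^{2\ell}\,\fh^{-1}(\nabla_p^jf_a,\nabla_p^jg_a)\,dp .
\]
Here $\fh^{-1}$ is the induced product on covariant $j$-tensors, and $\nabla^j_p$ denotes ordinary partial derivatives. Below $|f|_{-1,\ell}=0$.

\begin{proposition}\label{propcoer}
Let $\tilde\nu\ge\nu_0/2$ be bounded with all its derivatives. Then
\begin{align}
\ang{(X+\tilde\nu)f,f}_{j,\ell}&\ge c|\nabla_p^jf|_{0,\ell}^2-C|f|_{j-1,\ell}^2,\label{coer1}\\
\ang{(X+L)f,f}_{j,\ell}&\ge c|\nabla_p^jf|_{0,\ell}^2-C|f|_{j-1,\ell}^2-C|f|_0^2,\label{coer2}\\
|\ang{Z_Vf,f}_{j,\ell}|&\lesssim(|E|+|B|)\,|f|_{j,\ell}^2 .\label{coer3}
\end{align}
\end{proposition}

\begin{proof}
We have $\nabla_p^j(Xf)=\mathcal L_X\nabla_p^jf$ up to derivatives of $f$ of order less than $j$, with bounded coefficients. Integrate $X\big(\varpi^{2\ell}\fh^{-1}(\nabla_p^jf,\nabla_p^jf)\big)$ over $\R^3$. By Lemma \ref{lemmetric}, the contribution of $\mathcal L_X\nabla_p^jf$ is at most $\frac{j\eta}2\ang{f,f}_{j,\ell}\le\frac{\nu_0}4\ang{f,f}_{j,\ell}$ in absolute value. This proves \eqref{coer1}. The estimate \eqref{coer3} is the same integration by parts.

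By Theorem \ref{thmcoll}, $K_{\sqrt M}$ is compact on $H^j_\ell$. A bounded sequence in $H^j_\ell$ which tends to zero in $L^2$ tends to zero weakly. Hence $|K_{\sqrt M}f|_{j,\ell}\le\eta'|f|_{j,\ell}+C_{\eta'}|f|_0$ for each $\eta'>0$, uniformly in $y$ by norm continuity. Now \eqref{coer2} follows from \eqref{coer1}.
\end{proof}

\subsection{Relaxation at a fixed point}
Collisions do not act on the electric field. We recover its damping from a compensating term, in the manner of Kawashima \cite{Kw}.

\begin{proposition}\label{proplyap}
For each $(k,\ell)$ and $y$ there is an inner product $(\cdot,\cdot)_*$, with norm $|V|_*\approx|V|_{k,\ell}$, such that for all $U,V\in\bS$
\begin{align}
(\cA V,V)_*&\gtrsim|(I-\Pi)V|_{k,\ell}^2,\label{ly1}\\
|(\cN(U,V)+\cN(V,U),V)_*|&\lesssim|U|_{k+1,\ell}|V|_{k,\ell}^2,\label{ly2}\\
|(\cN(V,V),V)_*|&\lesssim|V|_0|V|_{k,\ell}^2+|V|_{k,\ell}\sum|V|_{i,\ell'}^2 .\label{ly3}
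\end{align}
The sum runs over $0\le i\le k$ and $\ell'\in\{0,\ell\}$, with $(i,\ell')\ne(k,\ell)$.
\end{proposition}

\begin{proof}
Since $V-(f^\perp,z(V)/\lambda^0,0)\in\cK$, we have $|(I-\Pi)V|_0\approx|f^\perp|_0+|z(V)|$. Put $\mathbf j(V)=\ang{\psi,f}=\ang{\psi,f^\perp}$. The matrix $\Psi=(\ang{\psi_i,\psi_j})$ of the three components of $\psi$ is positive definite. By \eqref{Aform} and an integration by parts in $X$,
\[
\mathbf j(\cA V)=-\Psi z(V)+O(|f^\perp|_0),\qquad z(\cA V)=O(|f^\perp|_0+|z(V)|).
\]
For a small $\eta_*>0$ the form
\[
q(V,V')=[V,V']-\eta_*\{\mathbf j(V)\cdot z(V')+\mathbf j(V')\cdot z(V)\}
\]
is therefore positive, and by \eqref{gap} it satisfies $q(\cA V,V)\gtrsim|(I-\Pi)V|_0^2$. Let $\tilde f$ be the first component of $(I-\Pi)V$. We define
\[
(V,V')_*=q(V,V')+\sum_{j=0}^k\eta_j\ang{\tilde f,\tilde f'}_{j,\ell},\qquad1\gg\eta_0\gg\dots\gg\eta_k>0 .
\]
The first component of $(I-\Pi)\cA V=\cA(I-\Pi)V$ is $(L+X)\tilde f-\lambda^0\psi\cdot\fe((I-\Pi)V)$. So \eqref{coer2} gives \eqref{ly1}.

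In \eqref{ly2} and \eqref{ly3} the only term which differentiates $V$ is the force term, $Z_Uf$ or $Z_Vf$. We estimate it by \eqref{coer3}. In the finite rank parts of $(\cdot,\cdot)_*$ we move its derivative onto a Schwartz function. The other terms are bounded by \eqref{bilin}.
\end{proof}

Let $Y'$ be $Y$ or $\{0\}\times\T^3$. Let $\fD$ be the class of smooth maps $U:[0,\infty)\times Y'\to\bS$ such that each seminorm of each derivative of $U(\tau,y)$ decays exponentially in $\tau$, uniformly in $y$. The rate may depend on the seminorm and on the derivative.

\begin{lemma}\label{lemrelax}
Let $U,G\in\fD$ and $H(0)\in C^\infty(Y';\bS)$. The solution of
\begin{equation}\label{linlayer}
\pa_\tau H+\cA H=\cN(U,H)+\cN(H,U)+G
\end{equation}
satisfies $H-H_\infty\in\fD$ for a smooth function $H_\infty(y)\in\cK$. Furthermore, if $G_0\in C^\infty(Y;\bS)$ and $\Pi G_0=0$, there is $V\in C^\infty(Y;\bS)$ with $\cA V=G_0$ and $\Pi V=0$.
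\end{lemma}

\begin{proof}
On each $H^k_\ell\times\R^6$, \eqref{linlayer} is a bounded perturbation of a transport equation in $p$. It has a global solution which is smooth in $y$. By \eqref{ly1} and \eqref{ly2},
\[
\pa_\tau|H|_*\le Ce^{-c\tau}|H|_*+C|G|_{k,\ell}.
\]
A derivative $\pa_y^\gamma H$ solves the same equation, with a source that involves fewer $y$ derivatives of $H$. By induction, every seminorm of every $\pa_y^\gamma H$ grows at most polynomially in $\tau$. Hence the right side of \eqref{linlayer} and its $y$ derivatives decay exponentially.

Applying $\Pi$, we see that $\Pi H$ converges exponentially to a smooth limit $H_\infty$. Applying $I-\Pi$ and using \eqref{ly1}, we see that $(I-\Pi)H$ decays exponentially in every seminorm. Its $y$ derivatives decay too, by interpolation with the polynomial bounds. The $\tau$ derivatives are given by the equation.

For the last statement take $U=G=0$ and $H(0)=G_0$. Then $\Pi H=0$, so $H\in\fD$, and $V=\int_0^\infty H\,d\tau$ has the required properties.
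\end{proof}

\section{The magnetohydrodynamic limit}\label{secMHD}

In this section we prove Theorem \ref{thmMHD}. We first construct an approximate solution, by a matched expansion of the type used for relaxation systems \cite{Yo}. We then estimate the remainder.

\subsection{The approximate solution}

\begin{lemma}\label{lemlayer}
Let $Y'=\{0\}\times\T^3$. If $r_0$ is small, the solution of $\pa_\tau U_0+\cA U_0=\cN(U_0,U_0)$ with $U_0(0)=V^0$ is global and belongs to $\fD$.
\end{lemma}

\begin{proof}
A local solution $U_0=(f,E,0)$ exists in each $H^k_\ell\times\R^6$, $k\ge1$, by the usual iteration. The equation is the spatially homogeneous form of \eqref{boltz} and \eqref{maxw2}. It conserves each particle number, so $\rho=0$. It therefore conserves the total momentum and energy, including those of the field. Thus \eqref{match} holds for $(f,E)$ at all times. For $\dot V\in\cK$ this gives
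\[
[U_0,\dot V]=-\dot\lambda\cdot(E\times\bar B)+\dot\lambda^0\big(\bar E\cdot E+\tfrac12|E|^2\big)+E\cdot\big(\bar B\times(\dot\lambda-\dot\lambda^0v)\big)=\tfrac12\dot\lambda^0|E|^2 .
\]
Hence $|\Pi U_0|_{k,\ell}\lesssim|U_0|_0^2$. By \eqref{ly1} and \eqref{ly3},
\[
\pa_\tau|U_0|_*^2+c|U_0|_*^2\le C|U_0|_0|U_0|_*^2+C|U_0|_0^4+C\sum|U_0|_{i,\ell'}^4 .
\]
For $k=\ell=0$ the sum is empty, and we obtain exponential decay when $r_0$ is small. Then $|U_0|_0$ is integrable in $\tau$, and induction on $(k,\ell)$ gives global existence and exponential decay of every seminorm. The $x$ derivatives solve linear equations of the form \eqref{linlayer}. As in Lemma \ref{lemrelax} they grow at most polynomially, and so they decay by interpolation.
\end{proof}

\begin{proposition}\label{propapp}
For each $m\ge2$ there are $V_k\in C^\infty(Y;\bS)$ and $U_k\in\fD$ such that
\[
V_\app=\sum_{k=1}^m\ep^kV_k(t,x)+\sum_{k=0}^m\ep^kU_k(t/\ep,x)
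\]
satisfies $V_\app(0)=V^0+\ep V^1$, $\cA V_1=S$, and
\begin{equation}\label{resid}
\ep(\pa_t+\cT)V_\app+\cA V_\app-\cN(V_\app,V_\app)-\ep S=\ep^{m+1}\mathcal R .
\end{equation}
The profiles are bounded uniformly in $\ep$, and $\mathcal R(t)$ is bounded in $C^\infty(\T^3;\bS)$ uniformly in $\ep$ and $t$.
\end{proposition}

\begin{proof}
The outer equations are $\cA V_1=S$ and, for $k\ge1$,
\begin{equation}\label{outer}
\cA V_{k+1}=\sum_{i+j=k+1,\ i,j\ge1}\cN(V_i,V_j)-(\pa_t+\cT)V_k .
\end{equation}
For the inner equations we expand the coefficients and the $V_j$ at $t=0$ in powers of $t=\ep\tau$. At order zero we find the equation of Lemma \ref{lemlayer}. At order $k\ge1$ we find
\begin{equation}\label{innereq}
\pa_\tau U_k+\cA U_k=\cN(U_0,U_k+V_k(0))+\cN(U_k+V_k(0),U_0)+G_k,
\end{equation}
where $G_k\in\fD$ depends only on profiles of index less than $k$. We require $U_1(0)+V_1(0)=V^1$, and $U_k(0)+V_k(0)=0$ for $k\ge2$.

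Suppose that the profiles of index less than $k$ are known, and that $\Pi$ annihilates the right side of the equation for $\cA V_k$. For $k=1$ this holds by Lemma \ref{lemstr}. Then Lemma \ref{lemrelax} determines $(I-\Pi)V_k$. The function $H=U_k+\Pi V_k(0)$ must solve an equation of the form \eqref{linlayer} with known source and known data. We solve it and set $\Pi V_k(0)=H_\infty$ and $U_k=H-H_\infty$.

It remains to choose $W=\Pi V_k$ for $t>0$ so that $\Pi$ annihilates the right side of \eqref{outer}. In a smooth basis of $\cK$ this is a symmetric hyperbolic system for $W$, by Lemma \ref{lemstr}. For $k\ge2$ it is linear, and so it is solvable on $Y$.

For $k=1$ it contains the quadratic term $\Pi\cN(W,W)$. Write $\varrho(W)=\sum e_a\int\sqrt{M_a}f_a\,dp$ for the charge of $W$. The current of $W\in\cK$ is $v\varrho(W)$. An integration by parts therefore gives
\[
[\cN(W,W),\dot V]=\varrho(W)\,\fe(W)\cdot(\dot\lambda-\dot\lambda^0v),\qquad\dot V\in\cK .
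\]
The component of the system along $\dot V=(e_a\sqrt{M_a},0,0)$ is
\[
\pa_t\varrho(V_1)+\nabla\cdot\big(v\varrho(V_1)+\mathbf j(V_1)\big)=0,
\]
and $\mathbf j(V_1)=\bar J-v\bar\rho$ because $\cA V_1=S$. So for the local solution, $\varrho(W)$ is the restriction of a function which is smooth on all of $Y$. Thus $W$ solves a linear system with smooth coefficients, and it extends to $Y$.

All terms of order at most $m$ in \eqref{resid} now cancel. The Taylor remainders are bounded, since powers of $\tau$ preserve $\fD$. Every bound depends on finitely many seminorms of $V^1$.
\end{proof}

\subsection{The remainder}
Fix $N\ge4$ and $m=2N+2$. Every seminorm of $V_\app(t)$ in $C^\infty(\T^3;\bS)$ that we use is bounded by a multiple of
\[
\fa(t)=\ep+e^{-ct/\ep},\qquad\text{and}\qquad\int_0^{t_*}\frac{\fa(t)}\ep\,dt\lesssim1 .
\]
The coefficient $D\log M$ in $\cT$ grows like $p^0$, while $\nu$ is bounded. We therefore use a version of Caflisch's decomposition \cite{Ca}. We look for
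\begin{gather*}
F^\ep=M+\sqrt M(f_\app+f)+\ep\omega g,\\
(E^\ep,B^\ep)=(\bar E,\bar B)+(E_\app,B_\app)+(E,B).
\end{gather*}
Put $W=(f,E,B)$, $V=V_\app+W$ and $g_*=\omega^{-1}\sqrt M(f_\app+f)$. Let $\cT_0$ be $\cT$ without the term $\frac12D\log M$. Let $\chi_R=\chi(|p|/R)$, with $R\ge1$ chosen below. By \eqref{kappa}, $\tilde\nu=\nu-\kappa e_a\hat p\cdot\bar E\ge\nu_0/2$. We solve, with zero initial data,
\begin{align}
\ep(\pa_t+\cT_0)W+\cA W&=\cN(V,W)+\cN(W,V_\app)+\ep\,\mathcal Cg-\ep^{m+1}\mathcal R,\label{eqW}\\
\ep Dg+(X+Z_V+\tilde\nu)g&=(1-\chi_R)K_\omega g-\omega^{-1}(D\sqrt M)f+\kappa e_a\hat p\cdot(E_\app+E)g\notag\\
&\quad+\Gamma_\omega(g_*,g)+\Gamma_\omega(g,g_*)+\ep\Gamma_\omega(g,g),\label{eqg}
\end{align}
where
\[
\mathcal Cg=\Big(\chi_RM^{-1/2}\omega K_\omega g,\ -\sum_ae_a\int(\hat p-v)\omega g_a\,dp,\ 0\Big).
\]
Adding $\sqrt M$ times the first component of \eqref{resid} and \eqref{eqW} to $\ep\omega$ times \eqref{eqg} gives \eqref{boltz}. The other components give \eqref{maxw2}.

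By \eqref{bilin} and the embedding $H^2(\T^3)\subset L^\infty$, the maps $\Gamma$ and $\Gamma_\omega$ are bounded on $H^N\times H^N$. The same embedding gives
\begin{equation}\label{commZ}
\|\pa_x^\alpha\pa_\beta(Z_Wg)-Z_W\pa_x^\alpha\pa_\beta g\|_{L^2}\lesssim\|(E,B)\|_{H^N}\|g\|_{H^N},\qquad|\alpha|+|\beta|\le N .
\end{equation}
So \eqref{eqW}--\eqref{eqg} consists of transport equations and a symmetric hyperbolic system, coupled by bounded terms. For fixed $\ep$ the usual iteration gives a local solution, continuous in $H^N$, which persists while its norm is bounded. We use the norm
\[
\|f\|_\ep^2=\sum_{|\alpha|+|\beta|\le N}\|(\ep\pa_x)^\alpha\pa_\beta f\|_{L^2}^2,\qquad\|f\|_\ep\le\|f\|_{H^N}\lesssim\ep^{-N}\|f\|_\ep,
\]
and its analogue for the fields. Put $\cE=\|W\|_\ep^2+\|g\|_\ep^2$.

\begin{proposition}\label{proprem}
There is $R$ such that, for small $\ep$, the solution of \eqref{eqW}--\eqref{eqg} exists on $[0,t_*]$ and satisfies $\cE\lesssim\ep^{2m}$.
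\end{proposition}

\begin{proof}
We work on an interval on which $\cE^{1/2}\le\ep^{2N+1}$. Write $\pa^\alpha=(\ep\pa_x)^\alpha$, and define
\begin{gather*}
\cE_0=\sum_{|\alpha|\le N}\int[\pa^\alpha W,\pa^\alpha W]\,dx,\qquad\cE_j=\sum_{|\alpha|\le N-j}\int\ang{\pa^\alpha f,\pa^\alpha f}_{j,0}\,dx\quad(1\le j\le N),\\
\cF_j=\sum_{|\alpha|\le N-j}\int\ang{\pa^\alpha g,\pa^\alpha g}_{j,0}\,dx\quad(0\le j\le N).
\end{gather*}
Their sum is equivalent to $\cE$. We apply $\pa^\alpha$ to the equations and take the corresponding products. The following terms contribute $O(\fa\,(\cE+\ep^{2m}))$.

\begin{enumerate}
\item The commutators of $\pa^\alpha$ with $\cA$, $X$, $\tilde\nu$ and $\ep\cT_0$. Each carries a factor $\ep$ and has total order at most $N$, since it gains at most one $p$ derivative and loses an $x$ derivative.
\item The terms in which $\ep\pa_t$ or $\ep\pa_x$ falls on the coefficients of the quadratic forms. By Lemma \ref{lemstr} these are all that remain of $\ep(\pa_t+\cT_0)$ in $\cE_0$.
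\item The bilinear terms with one factor $V_\app$. We use \eqref{bilin}, \eqref{coer3} and the Leibniz rule, with $V_\app$ in $L^\infty_x$.
\item The terms quadratic in $(W,g)$. The top order force terms are integrated by parts as in \eqref{coer3}. By \eqref{bilin} and \eqref{commZ}, the others have size $O(\ep^{-2N}\cE)=O(\ep\,\cE^{1/2})$ before the product is taken.
\item The terms $\ep\,\mathcal Cg$ and $\ep^{m+1}\mathcal R$.
\end{enumerate}
Since $[\cA\pa^\alpha W,\pa^\alpha W]\ge0$, we obtain
\begin{equation}\label{en0}
\ep\,\cE_0'\le C\fa\,(\cE+\ep^{2m}).
\end{equation}

For $j\ge1$ two further terms appear. The coupling $\lambda^0\psi\cdot\fe(\pa^\alpha W)$ has size $O(\cE_0^{1/2})$. The commutator of $\nabla_p^j$ with $\ep\hat p\cdot\nabla_x$ contains one more factor $\ep\pa_x$ and at most $j-1$ derivatives in $p$, so it has size $O(\sum_{i<j}\cE_i^{1/2})$. By \eqref{coer2},
\begin{equation}\label{enj}
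\ep\,\cE_j'+c\,\cE_j\le C\sum_{i<j}\cE_i+C\fa\,(\cE+\ep^{2m}),\qquad1\le j\le N .
\end{equation}
For $g$ we use \eqref{coer1} and \eqref{tail}. The function $\omega^{-1}D\sqrt M$ is bounded with all its derivatives. Thus
\begin{equation}\label{eng}
\ep\,\cF_j'+c\,\cF_j\le C_1\sum_{i<j}\cF_i+C_1R^{-2}\|g\|_\ep^2+C\|f\|_\ep^2+C\fa\,\cE,\qquad0\le j\le N,
\end{equation}
where $c$ and $C_1$ do not depend on $R$.

Add the inequalities \eqref{eng} with rapidly decreasing positive weights, and then fix $R$ so large that the term $R^{-2}\|g\|_\ep^2$ is absorbed. Add the inequalities \eqref{enj} in the same way, and add to them a small multiple of the first sum. We obtain a functional $\cD$ with $\cE_0+\cD\approx\cE$ and
\[
\ep\,\cD'+c\,\cD\le C\cE_0+C\fa\,(\cD+\ep^{2m}).
\]
Since $\fa/\ep$ has bounded integral, this gives $\cD(t)\lesssim\sup_{[0,t]}\cE_0+\ep^{2m}$. We insert this bound in \eqref{en0}, and Gronwall's inequality gives $\cE\lesssim\ep^{2m}$. As $m>2N+1$, this improves the assumed bound for small $\ep$. The continuity argument completes the proof.
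\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMHD}]
Proposition \ref{proprem} gives a solution with $\|W\|_{H^N}+\|g\|_{H^N}\lesssim\ep^{N+2}$. The bound \eqref{conv} follows from the size of $V_\app$. If $V^0=0$, then $U_0=0$ and $V_\app=O(\ep)$. Since $\mathbf j(V_1)=\bar J-v\bar\rho$, we have in $H^N$
\[
J^\ep-v\rho^\ep=\ep(\bar J-v\bar\rho)+O(\ep^2+e^{-ct/\ep}).
\]
Together with $\rho^\ep=\ep\nabla\cdot E^\ep$ this gives \eqref{convJ}.

For positivity and uniqueness $\ep$ is fixed. The function $G=F^\ep/\omega$ is bounded in $L^\infty_xH^1_p$, and it solves a transport equation with source $\Gamma_\omega(G,G)+\kappa e_a\hat p\cdot E^\ep G$. Its negative part $G^-$ satisfies
\[
\cG(\omega;G_a,G_b)\ge-\cG(\omega;G_a^-,|G_b|)-\cG(\omega;|G_a|,G_b^-).
\]
Multiplying the equation by $-G^-$ and using \eqref{bilin} with $k=\ell=0$, we get $\frac d{dt}\|G^-\|_{L^2}^2\lesssim\|G^-\|_{L^2}^2$. Hence $G^-=0$. The same $L^2$ estimate applies to the difference of two solutions and their fields, with the smaller of the two exponents $\kappa$. This proves uniqueness.
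\end{proof}

\section{The force-free limit}\label{secFF}

In this section $(\bar E,\bar B)$ is a smooth solution of \eqref{FF} on $Y$. We first construct the plasma which it carries. We then show that the pair is a limit of solutions of \eqref{MHD} with small density.

\subsection{The plasma carried by the field}

\begin{proposition}\label{propcarry}
The field $(\bar E,\bar B)$ carries a Maxwellian on all of $Y$.
\end{proposition}

\begin{proof}
The condition $\bar E=-v\times\bar B$ says that $\lambda^\mu$ lies in the timelike plane spanned by $(1,\bar E\times\bar B/|\bar B|^2)$ and $(0,\bar B)$. This is the plane in \eqref{carried}; it is tangent to the field sheets of \cite{GrJ}. It has a smooth basis of future null vectors $l_\pm$ with $l_+^\mu l_{-\mu}=-\frac12$. For a large constant $\gamma$ we write
\[
\lambda^\mu=\gamma\vartheta_+l_+^\mu+\gamma^{-1}\vartheta_-l_-^\mu,\qquad\vartheta_\pm>0,\qquad\vartheta=(\alpha_a,\vartheta_+,\vartheta_-).
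\]
Then $T^{-2}=\vartheta_+\vartheta_-$. So $n_a$, $h$ and $P$ are functions of $\vartheta$ alone, independent of $\gamma$. We have $\sum_a\int p^\mu M_a\,dp/p^0=P\lambda^\mu$. The derivatives of this vector in $\alpha_a$ and $\vartheta_\pm$ are $n_au^\mu$ and $\gamma^{\pm1}\Theta^{\mu\nu}l_{\pm\nu}$. After division by $\gamma$, \eqref{carried} therefore reads
\begin{equation}\label{stream}
\pa_\mu\big\{l_+^\mu\nabla_\vartheta(\vartheta_+P)+\gamma^{-2}l_-^\mu\nabla_\vartheta(\vartheta_-P)\big\}=\big(0,\ \Theta^{\mu\nu}\pa_\mu l_{+\nu},\ \gamma^{-2}\Theta^{\mu\nu}\pa_\mu l_{-\nu}\big).
\end{equation}
Taking $\gamma=1$ for a moment, we see that $\vartheta_\pm P=\sum_a\int(-2l_{\mp\mu}p^\mu)M_a\,dp/p^0$. These functions have positive definite Hessians in $\vartheta$. So \eqref{stream} is symmetric hyperbolic for all $\gamma^{-2}\ge0$. Since $l_\pm^\nu\pa_\mu l_{\pm\nu}=0$ and $\Theta^{\mu\nu}=P\eta^{\mu\nu}+hT^2\lambda^\mu\lambda^\nu$, its right side is a polynomial in $\gamma^{-2}$.

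We solve \eqref{stream} first at $\gamma^{-2}=0$, with any smooth neutral data. It is then a system of ordinary differential equations along the integral curves of $l_+$. Put $U=T\vartheta_+$ and $\iota=l_+^\mu l_-^\nu\pa_\mu l_{+\nu}$. Using $\pa P/\pa T=h/T$ at fixed $\alpha$, we find
\[
\nabla_\vartheta(\vartheta_+P)=\big(n_aU,\ P-\tfrac12h,\ -\tfrac12hU^2\big).
\]
The right side of \eqref{stream} is $(0,\ P\pa_\mu l_+^\mu+h\iota,\ -hU^2\iota)$. The first and last components, and the product of the system with $\vartheta$, give
\[
\pa_\mu(n_aUl_+^\mu)=0,\qquad\pa_\mu(hU^2l_+^\mu)=2\iota hU^2,\qquad\pa_\mu\Big\{\Big(\frac hT-\sum_a\alpha_an_a\Big)Ul_+^\mu\Big\}=0 .
\]
Let $n=\sum n_a$. It follows that $n_aU$ and $hU^2$, and hence $n^2/h$, stay bounded above and below on $[0,t_*]$. The fractions $x_a=n_a/n$ and the entropy $h/(nT)-\sum x_a\alpha_a$ are constant along the curves. Since $\alpha_a=\log(x_an/Z_a)$, we get
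\[
n\approx\prod_a\big(Z_a(T)\,e^{h_a(T)/T}\big)^{x_a}.
\]
By the asymptotics of the Bessel functions, $h_a\approx1+T$, while $Z_ae^{h_a/T}\approx T^{3/2}$ for $T\le1$ and $Z_ae^{h_a/T}\approx T^3$ for $T\ge1$. Thus $n^2/h\approx T^{3/2}$ for $T\le1$ and $n^2/h\approx T^2$ for $T\ge1$. So $T$ stays in a compact subset of $(0,\infty)$, and then so do $n_a$ and $U$. The solution for $\gamma^{-2}=0$ is therefore smooth on all of $Y$.

By persistence under perturbation, \eqref{stream} has a smooth solution on $Y$ with the same data for all large $\gamma$. Neutrality is propagated by $\pa_\mu(n_au^\mu)=0$.
\end{proof}

\subsection{Large magnetization}
We now regard $(\alpha_a,\lambda^0,\lambda,B)$, with $B\ne0$, as a state, and put $E=-v\times B$. We choose coordinates which separate the field from the plasma. The map $(E,B)\mapsto(B/|B|,E+B)$ identifies $\{E\cdot B=0,\ |E|<|B|\}$ with an open subset of $S^2\times\R^3$. The latter is identified with an open subset of $\R^5$ by $(\mathbf b,\xi)\mapsto(e^{\xi_1}\mathbf b,\xi_2,\xi_3)$. Let $\bw_1\in\R^5$ be the resulting coordinates, and let $\bw_2=(\alpha_a,\lambda^0,\lambda\cdot B/|B|)$. Then $\bw=(\bw_1,\bw_2)$ is a global coordinate system for the states, and $(E,B)$ depends only on $\bw_1$.

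A variation of the state satisfies $\lambda^0(\dot E+v\times\dot B)=B\times(\dot\lambda-\dot\lambda^0v)$. So the variations are exactly the vectors $\dot V$ allowed in \eqref{weak}. Form $S$ from $(\delta M,E,B)$, and require $[S,\dot V]=0$ for all variations. This is a system
\begin{equation}\label{sym}
\big(\sA^\mu(\bw)+\delta\,\sC^\mu(\bw)\big)\pa_\mu\bw=0 .
\end{equation}
The matrices $\sA^\mu$ come from the field part of \eqref{inner}. They are symmetric by Lemma \ref{lemstr}, only their blocks $\sA_{11}^\mu$ are nonzero, and $\sA^0_{11}>0$. The symmetric matrices $\sC^\mu$ are given by
\[
\dot\bw\cdot\sC^\mu\dot\bw=\sum_a\int(\dot\alpha_a+\dot\lambda\cdot p-\dot\lambda^0p^0)^2\,p^\mu M_a\frac{dp}{p^0},
\]
and $\sC^0_{22}>0$.

A smooth solution of \eqref{sym} which is initially neutral, with $\nabla\cdot B=0$, gives a solution $(\delta M,E,B)$ of \eqref{MHD}. Indeed, first vary only $B$ in \eqref{weak}. The map $\dot B\mapsto\dot B+v\times(v\times\dot B)$ is invertible, so $\pa_tB+\nabla\times E+v\nabla\cdot B=0$. Hence $\nabla\cdot B$ remains zero. The other variations then give the conservation laws, and these propagate neutrality.

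Let $\bar\bw$ be the state formed by $(\bar E,\bar B)$ and a Maxwellian which it carries. By \eqref{weak}, \eqref{FF} and \eqref{carried},
\begin{equation}\label{limit}
\sA_{11}^\mu(\bar\bw_1,\bw_2)\,\pa_\mu\bar\bw_1=0\quad\text{for every admissible }\bw_2,\qquad\big(\sC^\mu(\bar\bw)\pa_\mu\bar\bw\big)_2=0 .
\end{equation}
In the first identity we used that $\bar J\cdot\bar E=v\cdot(\bar\rho\bar E+\bar J\times\bar B)=0$.

\begin{proposition}\label{propmag}
For small $\delta>0$ the solution of \eqref{sym} with $\bw(0)=\bar\bw(0)$ is smooth on $Y$, and $\sup_t\|\bw-\bar\bw\|_{H^N}\lesssim\delta$.
\end{proposition}

\begin{proof}
Put $\Phi(y,\bw)=\sA^\mu_{11}(\bw)\pa_\mu\bar\bw_1(y)$. By \eqref{limit}, both $\Phi$ and $\pa_{\bw_2}\Phi$ vanish at $\bw=\bar\bw(y)$. Let $\mathbf c$ solve the linear symmetric hyperbolic problem
\[
\sA_{11}^\mu(\bar\bw)\pa_\mu\mathbf c+\pa_{\bw_1}\Phi(y,\bar\bw)\,\mathbf c=-\big(\sC^\mu(\bar\bw)\pa_\mu\bar\bw\big)_1,\qquad\mathbf c(0)=0 .
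\]
We write $\bw-\bar\bw=\Delta=(\delta\mathbf c+r_1,\ \delta^{-1/2}r_2)$, and divide the second block of \eqref{sym} by $\sqrt\delta$. This gives
\[
\begin{pmatrix}\sA_{11}^\mu+\delta\sC_{11}^\mu&\sqrt\delta\,\sC_{12}^\mu\\ \sqrt\delta\,\sC_{21}^\mu&\sC_{22}^\mu\end{pmatrix}(\bw)\ \pa_\mu r=\begin{pmatrix}G_1\\G_2\end{pmatrix},\qquad r(0)=0,
\]
where
\begin{align*}
G_1&=-\Phi(y,\bw)-\delta\sA_{11}^\mu(\bw)\pa_\mu\mathbf c-\delta\big(\sC^\mu(\bw)\pa_\mu\bar\bw\big)_1-\delta^2\sC_{11}^\mu(\bw)\pa_\mu\mathbf c,\\
G_2&=-\sqrt\delta\,\big(\sC^\mu(\bw)\pa_\mu\bar\bw\big)_2-\delta^{3/2}\sC_{21}^\mu(\bw)\pa_\mu\mathbf c .
\end{align*}
The matrices are symmetric, and the coefficient of $\pa_tr$ is positive uniformly for small $\delta$.

Assume that $\|r\|\le\delta$, all norms being those of $H^N$. Then $\|\Delta\|\lesssim\delta+\delta^{-1/2}\|r\|\lesssim\sqrt\delta$. We expand about $\bar\bw$, and use \eqref{limit} and the equation for $\mathbf c$. This gives
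\begin{align*}
\|G_1\|&\lesssim\|r_1\|+\|\Delta\|^2+\delta\|\Delta\|+\delta^2\lesssim\|r\|+\delta^2,\\
\|G_2\|&\lesssim\sqrt\delta\,\|\Delta\|+\delta^{3/2}\lesssim\|r\|+\delta^{3/2}.
\end{align*}
In particular $\pa_tr=O(\delta)$ in $H^{N-1}$, so $\pa_t\bw$ is bounded. The energy estimate gives $\|r\|\lesssim\delta^{3/2}$ uniformly in $\delta$, which improves the assumed bound. So the solution exists on $Y$, it is smooth, and $\|\Delta\|\lesssim\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmFF}]
The existence of $M$ is Proposition \ref{propcarry}. For small $\delta$, Proposition \ref{propmag} gives a smooth solution $(\delta M^\delta,E^\delta,B^\delta)$ of \eqref{MHD} on $Y$. Its data are $(\delta M,\bar E,\bar B)(0)$, and
\[
\sup_t\Big\{\|M^\delta-M\|_{H^N}+\|(E^\delta-\bar E,B^\delta-\bar B)\|_{H^N}\Big\}\lesssim\delta .
\]
The data \eqref{dataFF} satisfy \eqref{gauss}, and they are nonnegative when $\ep/\delta$ is small. Relative to this solution of \eqref{MHD}, they have the form \eqref{data} with $V^0=0$. By Theorem \ref{thmMHD}, for small $\ep$ the kinetic solution exists on $Y$, is unique and nonnegative, and lies within $C_\delta\,\ep$ of $(\delta M^\delta,E^\delta,B^\delta)$ in $H^N$. We decrease $\ep_0(\delta)$ so that $C_\delta\,\ep_0(\delta)\le\delta^2$, and the theorem follows.
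\end{proof}

\end{document}
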